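# Smooth models for odometers and for all systems of subpolynomial entropy growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every nonatomic ergodic transformation generated by partitions of subpolynomial entropy growth is isomorphic to a volume-preserving $C^\infty$ diffeomorphism of $\mathbb T^3$. This includes every nonatomic ergodic transformation with discrete spectrum. In particular, odometers have smooth models, and Diophantine rotations have non-standard smooth models. All our models are perturbations of one map, built from a Stepanoff flow.

## 1. Introduction

A *smooth model* of a measure-preserving transformation is a measurably isomorphic $C^\infty$ diffeomorphism of a compact manifold, preserving a smooth positive volume. The question of which transformations have one goes back to von Neumann. See [FK, §7] and [FW1].

**Previous results.** Finite entropy is necessary, by Kushnirenko's theorem. A recent preprint [O] shows that even zero entropy is not sufficient. General realization theorems hold if one allows homeomorphisms or singular measures [LT], or noncompact manifolds [AOW].

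On compact manifolds, Anosov and Katok [AK] realized certain Liouville translations. Fayad, Saprykina and Windsor [FSW] realized every Liouville circle rotation on manifolds other than the circle. Benhenda [B] treated certain toral translations with one prescribed Liouville coordinate. Foreman and Weiss [FW2] realized uniform circular systems with rapidly growing parameters.

All these constructions need very fast periodic approximation, and two basic problems have remained open.

1. Does an odometer have a smooth model? It was not even known whether a smooth system can have an odometer factor [FW1, §1].
2. Does a Diophantine circle rotation have a smooth model on a manifold other than the circle [FK, FSW]?

**New results.** We answer both questions affirmatively. Let $T$ be an invertible ergodic transformation of a nonatomic standard probability space $(X,\mu)$. We identify finite partitions with finite-valued functions. Write $H_\ell(P)$ for the Shannon entropy of $(P,P\circ T,\dots,P\circ T^{\ell-1})$. Call $P$ *slow* if $H_\ell(P)=O(\ell^\varepsilon)$ for every $\varepsilon>0$.

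**Theorem 1.** *There is an area-preserving $C^\infty$ flow $\phi^t$ on $\mathbb T^2$, with one stationary point $o$, that has the following property. Let $d\ge3$ and let $g=\phi^1\times\mathrm{id}$ on $\mathbb T^d$. If the slow partitions generate the $\sigma$-algebra of $X$, then $T$ is isomorphic to $(f,\mathrm{Leb})$ for some Lebesgue-preserving $C^\infty$ diffeomorphism $f$ of $\mathbb T^d$.*

*One can take $f$ arbitrarily $C^\infty$-close to $g$, and equal to $g$ outside any given neighbourhood of $\{o\}\times\mathbb T^{d-2}$.*

**Corollary 2.** *The following nonatomic ergodic systems have smooth models on every $\mathbb T^d$, $d\ge3$:*

* *all systems with discrete spectrum, including all odometers and all irrational rotations;*
* *all interval exchanges;*
* *all subshifts whose word complexity satisfies $\log p(\ell)=O(\ell^\varepsilon)$ for every $\varepsilon>0$, such as Chacon's transformation and primitive substitutions.*

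*Proof.* Pull back a partition of the circle into $k$ arcs by an eigenfunction. The result has at most $k\ell$ names of length $\ell$, and such partitions generate when the spectrum is discrete. For an interval exchange, a partition into intervals has $O(\ell)$ names. For a subshift, use the time-zero partition. ∎

The theorem makes no claim about surfaces or analytic models.

**The idea.** Briane and Hervé [BH, §4] study Stepanoff flows, that is, irrational linear flows multiplied by a speed $\rho\ge0$ with zeros. They determine an invariant measure from its flux, the measure multiplied by $\rho$. When $1/\rho$ is integrable, the flow preserves the density $1/\rho$, and almost every orbit keeps a nonzero asymptotic speed despite the stationary points.

We choose $1/\rho$ barely integrable. This gives Rokhlin towers whose two ends lie in regions that are small in measure, geometrically well shaped, and crossed extremely slowly. In those regions a $C^\infty$-small perturbation has time to perform a complicated rearrangement of the tower. Slowness thus replaces the Liouville condition in the conjugation method of [AK].

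We also borrow three devices: the baker's map as a tape of digits [M], amplification of tiny maps by conjugation as in work on distortion [CF, A], and Beneš's factorization of permutations [Be].

**Conventions.** Logarithms are in base 2, and statements involving $n$ are for large $n$. *Most* means outside a set of probability $O(n^{-2})$. A law is *nearly uniform* if it is within $O(n^{-2})$ of uniform in total variation.

A sequence is *moderate* if it is bounded by $2^{o(n^2)}$. A sequence of maps is moderate if, for each $k\ge1$, its derivatives of order $k$ have a moderate bound. Composing two moderate maps gives a moderate map. The inverse of a moderate map is moderate if the reciprocal of its Jacobian is.

## 2. The flow

### 2.1 Construction

Let $\alpha$ have continued fraction denominators $q_{n+1}=a_nq_n+q_{n-1}$, with $a_n=8^n$. Then $\log q_n\asymp n^2$, so a moderate sequence divided by $q_n$ tends to zero. Let $\theta_n$ be $q_n\alpha$ minus the nearest integer. Recall that
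$$|\theta_{n-1}|=a_n|\theta_n|+|\theta_{n+1}|,\qquad q_n|\theta_{n-1}|=1-O(8^{-n}),$$
and that $\|k\alpha\|\ge|\theta_{n-1}|$ for $0<k<q_n$.

For $n\ge2$, consider the intervals $\theta_n\cdot(t,\,t+|\theta_{n-1}/\theta_n|)\subset\mathbb T$, of length $|\theta_{n-1}|$. Let $b_n$ be the average of their indicators against a fixed smooth probability density in $t$, supported in $(-3,-2)$. Then:

* $\int b_n=|\theta_{n-1}|$ and $|b_n^{(k)}|\le C_k|\theta_n|^{-k}$;
* $b_n=1$ on $\theta_n\cdot[-2,a_n-3]$;
* $b_{n+1}$ is supported in $(-|\theta_n|,|\theta_n|)$, where $b_n=1$.

Put $I_n=\theta_n\cdot(-1,a_n-4)$. A point $u\in I_n$ lies in every averaged interval, and so does $u+\theta_n$. Hence
$$b_n(u)=b_n(u+q_n\alpha)=1,\qquad b_n(u+k\alpha)=0\quad(0<k<q_n).\tag{1}$$

For all $u\in\mathbb T$ and all $N$ we also have
$$\Big|\sum_{k=0}^{N-1}b_n(u+k\alpha)-N\int b_n\Big|\le4.\tag{2}$$
Indeed, for an interval $J$ of length $|\theta_{n-1}|$, the function $1_J-|J|$ equals $\pm(\varphi(\cdot+q_{n-1}\alpha)-\varphi)$, where $\varphi$ is a translate of the fractional part. Its Birkhoff sums are therefore differences of two Birkhoff sums of $\varphi$ of length $q_{n-1}$. By the Denjoy–Koksma inequality, each of these is within 2 of $q_{n-1}/2$.

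Represent $\mathbb T^2$ as $\mathbb T\times[-\frac12,\frac12]$, with coordinates $(u,v)$ and with $(u,\frac12)\sim(u+\alpha,-\frac12)$. Choose smooth functions $0\le\kappa_n(v)\le1$, equal to 1 for $|v|\le\frac1{2n+1}$, supported in $|v|<\frac1{2n}$, with $|\kappa_n^{(k)}|\le C_kn^{2k}$. Set
$$\nu_n=\frac{2^{-n}}{|\theta_{n-1}|}\asymp2^{-n}q_n,\qquad w(u,v)=1+\sum_{n\ge2}\kappa_n(v)\big(\nu_nb_n(u)-2^{-n}\big)\ge\tfrac12 .$$
The supports $\mathcal K_n$ of $b_n(u)\kappa_n(v)$ decrease to the origin, and $b_n\kappa_n=1$ on $\mathcal K_{n+1}$. With $\rho=1/w$, the Stepanoff field $\rho\,\partial_v$ preserves $w\,du\,dv$.

Since $\int w\,du=1$ for each $v$, the formula
$$\Omega(u,v)=\Big(-\tfrac12+\int_{-1/2}^u w(u',v)\,du',\ v\Big)$$
defines a homeomorphism of $\mathbb T^2$ taking $w\,du\,dv$ to Lebesgue measure.

**Lemma 3.** *The map $\Omega$ is a diffeomorphism off the origin. On $\mathcal K_n\setminus\mathcal K_{n+1}$, the map $(q_nu,v)\mapsto\Omega(u,v)$ and its inverse are moderate. The field $\Omega_*(\rho\partial_v)$, extended by zero at $o=\Omega(0,0)$, is smooth and divergence free.*

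*Proof.* The first component of $\Omega$ is
$$u+\sum_j\kappa_j(v)\Big(\int_{-1/2}^u\nu_jb_j-2^{-j}(u+\tfrac12)\Big).$$
Work near a point outside $\mathcal K_{n+1}$, in the variables $(q_nu,v)$. For $j\le n$, the $k$th derivatives of the $j$th term are $O(2^{-j}a_n^k)$. For $j>n$, either $\kappa_j$ vanishes or the integral is locally constant, so these derivatives are $O(2^{-j}j^{2k})$. Thus the map is smooth and moderate. On $\mathcal K_n$ its Jacobian is $w/q_n\ge\nu_{n-1}/q_n\asymp16^{-n}$, so its inverse is moderate there.

Let $\mathcal H$ be the first component of $\Omega^{-1}$. Then $\Omega_*(\rho\partial_v)=(-\partial_2\mathcal H,\partial_1\mathcal H)$. On $\Omega(\mathcal K_n\setminus\mathcal K_{n+1})$ the function $q_n\mathcal H$ is moderate. Hence all derivatives of $\mathcal H$ tend to zero at $o$. ∎

Let $\phi^t$ be the flow of this field. Extend it to $\mathbb T^d$, acting trivially on $z\in\mathbb T^{d-2}$.

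### 2.2 Flow boxes

Put
$$h_n=\lfloor(1-n^{-2})q_n\rfloor,\qquad N_n=4^{-n}q_n,\qquad \Delta=(0,1)\times\mathbb T^{d-2}.$$
Note that $q_{n-1}=O(2^{-n}N_n)$. Let $u_n:(0,1)\to I_n$ be the increasing affine bijection, and define
$$\Gamma_n(s,x,z)=\phi^s\big(\Omega(u_n(x),\tfrac12),z\big).$$
In these coordinates $g$ is $s\mapsto s+1$.

**Lemma 4.** *There are intervals $E_n^-\subset(-\infty,0)$ and $E_n^+\subset(h_n,\infty)$, of length $N_n$ and with convex hull $J_n$, such that the following hold.*

*(i) $\Gamma_n$ embeds $J_n\times\Delta$ with constant Jacobian $|I_n|$, and $h_n|I_n|=1-O(n^{-2})$. We call the image **box $n$**, and the images of $E_n^\pm\times\Delta$ its **ramps**.*

*(ii) The ramps lie in $\Omega(\mathcal K_n)\times\mathbb T^{d-2}$ and are disjoint from all earlier boxes. On the ramps, the chart $(\sigma,x,z)\mapsto\Gamma_n(q_n\sigma,x,z)$ and its inverse are moderate.*

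*(iii) There is a number $\bar h_n=q_n(1+O(2^{-n}))$ such that, for $0\le i\le a_n-5$,*
$$\Gamma_{n+1}(s,x,z)=\Gamma_n(s-t_i(x),\alpha_i(x),z),$$
*where $t_i=i\bar h_n+O(q_{n-1})$ and $|t_i'|\le2^{O(n^2)}$. The maps $\alpha_i:(0,1)\to(0,1)$ are affine with a common slope. Their images are disjoint and have total length $1-O(8^{-n})$.*

*Proof.* We work in the coordinates $(u,v)$. The orbit of $(u,\frac12)$ crosses the strip $|v|\le\frac12$ successively along the lines $u+k\alpha$. Call the $k$th crossing *passage $k$*, so that passage 0 ends at time 0.

Put $\bar\kappa_j=\int\kappa_j$ and
$$\tau_n=1-\sum_{j\ge2}2^{-j}\bar\kappa_j+\sum_{2\le j<n}\bar\kappa_j\nu_jb_j .$$
The duration of a passage is given by the function $\tau_n+\sum_{j\ge n}\bar\kappa_j\nu_jb_j$. We have $\int\tau_n=1-O(2^{-n})$. By (2), every Birkhoff sum of $\tau_n$ is within $O(q_{n-1})$ of its mean.

For $u\in I_n$, follow the orbit from $v=\frac1{2n+2}$ in passage 0 to $v=-\frac1{2n+2}$ in passage $q_n$. These segments form an embedded flow box, because any $q_n$ consecutive translates $I_n+k\alpha$ are disjoint. By (1), they avoid $\mathcal K_{n+1}$. The Jacobian in (i) comes from $w\,du\,dv=du\,ds$.

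The two ends of these segments, where $\frac1{2n+2}<|v|<\frac1{2n+1}$, lie in $\mathcal K_n$. They therefore miss the earlier boxes. On the ends, $w$ is a constant $w_n\asymp2^{-n}q_n$, so crossing an end takes time $\asymp n^{-2}2^{-n}q_n\gg N_n$.

The initial end occupies an interval of negative times that does not depend on $u$. The final end begins at time
$$t(u)=\text{const}+\sum_{k=1}^{q_n-1}\tau_n(u+k\alpha),\qquad\text{const}\ge0.$$
This exceeds $h_n$ and has oscillation $O(q_{n-1})$. So we can choose $E_n^\pm$ such that the ramps lie inside the two ends.

The function $t(u_n(x))/q_n$ has bounded derivatives of each order. Indeed, $|I_n|\le|\theta_j|$ for $j<n$, and only $O(q_n|\theta_{j-1}|)$ of the points $u+k\alpha$ lie in the support of $b_j$. On the final ramp, $v=\text{const}+(q_n\sigma-t)/w_n$. On the initial ramp the same formula holds without $t$. Thus $(\sigma,x)\mapsto(q_nu,v)$ and its inverse are moderate, and Lemma 3 gives (ii).

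For (iii), the intervals $I_{n+1}+i\theta_n$, $0\le i\le a_n-5$, are disjoint and fill a fraction $1-O(8^{-n})$ of $I_n$. Let $u\in I_{n+1}$. By (1), applied at levels $n$ and $n+1$, the orbit of $(u,\frac12)$ reaches $(u+i\theta_n,\frac12)$ at time
$$t_i=i\bar\kappa_n\nu_n+\sum_{k=1}^{iq_n}\tau_n(u+k\alpha).$$
Take $\bar h_n=\bar\kappa_n\nu_n+q_n\int\tau_n$. Termwise differentiation gives the bound on $t_i'$. ∎

## 3. Rearranging a box by a small perturbation

Let $Y=[0,1)^d$, with coordinates $y=(s,x,z)$. For $j\in\mathbb Z$ write $y+j=(s+j,x,z)$. Let $\mathcal D_L$ be the partition of $Y$ into dyadic cubes of side $2^{-L}$, and let $[y]_L$ be the cube containing $y$.

Fix a moderate sequence of positive integers $L_n$. A *rearrangement of level $n$* is a map of $\mathbb R\times[0,1)^{d-1}$ of the form
$$\Psi_n(y+j)=\pi(y)+j+\vartheta(y).$$
Here $\pi$ permutes the cubes of $\mathcal D_{L_n}$ by translations. The function $\vartheta$ is integer valued, constant on these cubes, and satisfies $|\vartheta|\le nq_{n-1}$.

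**Proposition 5.** *For any rearrangement $\Psi_n$ there is a volume-preserving diffeomorphism $\psi_n$, supported in box $n$, with the following properties.*

*(a) For most $y\in Y$, we have $\psi_n\Gamma_n(y+j)=\Gamma_n\Psi_n(y+j)$ for all integers $j\in[N_n,h_n-N_n]$.*

*(b) The commutator $e_n=\psi_ng\psi_n^{-1}g^{-1}$ is supported in the ramps of box $n$, and $e_n\to\mathrm{id}$ in $C^\infty$.*

*The estimates are uniform in the choice of $\Psi_n$.*

### 3.1 Factorization into gates

Put $K=d^2L_n$ and $M=nK+n^3$. In the following list, $z$ is any one of the last $d-2$ coordinates and $J\subset[0,1)$ is an interval. A *gate* is one of these maps or its inverse.

* **(G1)** The quarter-turn of $J\times[0,1)$ in the $(x,z)$-plane, for $J=[0,1)$, $[0,\frac12)$ or $[\frac12,1)$. This is $(x,z)\mapsto(1-z,x)$ rescaled to that rectangle, and the identity elsewhere.
* **(G2)** $z\mapsto z+\frac12 1_J(x)\bmod1$.
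* **(G3)** $z\mapsto z+2^{-M}1_E(s)\bmod1$, where $E$ is a 1-periodic union of dyadic intervals of length $2^{-K}$.
* **(G4)** $s\mapsto s+t1_J(x)$, where $|t|\le nq_{n-1}$. This gate is *long* if $|t|>1$.

**Lemma 6.** *Modulo null sets, $\Psi_n$ is a product of a moderate number of gates, of which $O(n^2)$ are long.*

*Proof.* Write $s_i,x_i,z_i$ for the binary digits after the point.

*Step 1: the baker's map.* Turn both half-squares, turn the whole square back, and add $\frac12$ to $z$. The result is
$$B(x,z)=\big(2x-x_1,\ (z+x_1)/2\big).$$
It shifts the sequence $\dots z_2z_1\,.\,x_1x_2\dots$ one place to the left.

*Step 2: amplification.* Let $G$ be the gate (G3), and put $F=B^{-M}GB^M$. The map $F$ changes only $x$, in a way that depends only on $(s,x)$. It flips $x_1$ exactly when $s\in E$.

Let $C$ be the gate $z\mapsto z+x_1/2$. Then $F^{-1}CFC$ flips $z_1$ when $s\in E$, and does nothing else. Conjugating by $B$ gives a map $V_E$ that flips $x_1$ when $s\in E$, and does nothing else. It is a product of $O(M)$ gates.

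*Step 3: exchanging digits.* Fix $j\le K$. Put $V=V_{\{s_j=0\}}$, and let $U$ be the gate $s\mapsto s+2^{-j}x_1$. In the coordinates $(s,x_1)$, the map $V$ exchanges $(s,0)$ and $(s,1)$ whenever $s_j=0$. The map $VU$ sends these two points to $(s,1)$ and $(s+2^{-j},1)$. Therefore $(VU)V(VU)^{-1}$ flips $s_j$ exactly when $x_1=1$.

Composing this map on both sides with $V_{\{s_j=1\}}$ exchanges the digits $s_j$ and $x_1$. After conjugating by powers of $B$, we can exchange $s_j$ with any $x_i$ or $z_i$, $i\le K$, using $O(M)$ gates.

*Step 4: permuting cubes.* Every permutation of $\{0,1\}^k$ is a product of $2k-1$ maps, each flipping one digit on a set defined by the other digits [Be]. To see this, join the last $k-1$ digits of each string to those of its image, and properly 2-colour the edges of the resulting 2-regular bipartite multigraph. The permutation then factors as a controlled flip of the first digit, a permutation preserving that digit, and another such flip. Now use induction.

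Let $L\le dL_n$. By Step 3, we can move the $dL$ digits describing $[y]_L$ into positions $s_1,\dots,s_{dL}$. To perform a controlled flip of $s_j$, exchange it with $x_1$, apply a suitable $V_E$, and exchange back. After all the flips, undo the initial exchanges. This realizes any permutation of $\mathcal D_L$ by translations, using $O(KM)$ gates, none of them long.

*Step 5: the shift.* By binary expansion, $\vartheta$ is a sum of $O(n^2)$ functions $t1_A$. Here $t$ is an integer with $|t|\le nq_{n-1}$, and $A$ is a union of cubes of $\mathcal D_{L_n}$. Some permutation of $\mathcal D_{dL_n}$ takes $A$ to $\{x<|A|\}$. It conjugates the shift by $t1_A$ to one gate (G4).

Altogether we have used $O(n^2KM)$ gates. ∎

### 3.2 Proof of Proposition 5

Write $\Psi_n=G_1\cdots G_R$ as in Lemma 6. Set $\omega_r=n^{-3}$ if $G_r$ is long, and $\omega_r=1/(nR)$ otherwise. Put
$$\delta_r=n^{-2}\omega_r,\qquad \ell_r=\omega_rN_n .$$
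Then $\sum\omega_r=O(1/n)$. Both $1/\delta_r$ and $q_n/\ell_r$ are moderate, uniformly in $r$.

Let $J^0$ be the interval between $E_n^-$ and $E_n^+$. Let $J^r$ be the $10\ell_r$-neighbourhood of $J^{r-1}$. All these intervals lie in $J_n$.

Fix $r$, and drop it from $G_r,\delta_r,\ell_r$. Choose a cutoff $\chi(s)$, equal to 1 within distance $5\ell$ of $J^{r-1}$ and to 0 beyond distance $6\ell$, with $|\chi^{(k)}|\le C_k\ell^{-k}$. We define a compactly supported volume-preserving diffeomorphism $\hat G$ of $\mathbb R\times\Delta$. The same formula with $\chi\equiv1$ defines a map $\tilde G$ that commutes with $s\mapsto s+1$. We will arrange that:

* $\tilde G=G$ outside a set of measure $O(\delta)$ per period;
* $\hat G$ and $\tilde G$ change $s$ by at most $\ell$;
* $\hat G^{\pm1}$ are moderate in the coordinates $(s/\ell,x,z)$.

For inverse gates we take the inverse maps.

*(G1).* Rescale the rectangle to $[-1,1]^2$, and take an even integer $p\asymp1/\delta$. Let $\mathsf r(\cdot)\in[1,\sqrt2]$ be the radial function of the unit $\ell^p$ ball. At a point with polar angle $\gamma$, use the coordinates
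$$I=\|\cdot\|_p^2,\qquad \Theta=\int_0^\gamma\mathsf r^2\Big/\int_0^{2\pi}\mathsf r^2\in\mathbb T.$$
Area is a constant multiple of $dI\,d\Theta$, and the quarter-turn is $\Theta\mapsto\Theta+\frac14$.

Define $\hat G$ by $\Theta\mapsto\Theta+\chi(s)\zeta(I)/4$. Here $\zeta$ is a cutoff equal to 1 on $[\delta,1-\delta]$ and supported in $[\delta/2,1-\delta/2]$. On this support, the derivatives of $\zeta$, of the coordinate change and of its inverse are bounded by powers of $1/\delta$. The $\ell^p$ ball contains $2^{-1/p}[-1,1]^2$, so the exceptional area is $O(\delta)$.

*(G2).* Use $z\mapsto z+\frac12\chi(s)\beta(x)$. Here $\beta\in C_c^\infty(0,1)$ equals $1_J$ outside a set of measure $O(\delta)$, and $|\beta^{(k)}|\le C_k\delta^{-k}$.

*(G3).* Use $z\mapsto z+2^{-M}\chi(s)\beta(x)\varphi(s)$, with $\beta$ as above for $J=[0,1)$. The function $\varphi$ is 1-periodic, equals $1_E$ outside a set of measure $O(\delta)$ per period, and satisfies $|\varphi^{(k)}|\le C_k(2^K/\delta)^k$. This map is moderate because $2^{-M}(\ell2^K/\delta)^k\to0$ for each $k$.

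*(G4).* Modify $\beta$ on $(0,\delta)$ so that $\int\beta=0$ and $|\beta^{(k)}|\le C_k\delta^{-k-1}$. Take the time-one map of the divergence-free field
$$t\Big(\chi(s)\beta(x)\,\partial_s-\chi'(s)\Big(\int_0^x\beta\Big)\partial_x\Big).$$
In the coordinates $(s/\ell,x)$, its $C^k$ norm is $O(|t|\ell^{-1}\delta^{-k-1})$. Its $C^1$ norm tends to zero: it is $O(n^{14}2^{-n})$ for a long gate, and a moderate multiple of $1/q_n$ otherwise. So the time-one map changes $s$ by at most $\ell$. By Gronwall's inequality, this map and its inverse are moderate.

Now consider the commutator $e^{(r)}=\hat G_rg\hat G_r^{-1}g^{-1}$. We have $\hat G_r^{\pm1}=\tilde G_r^{\pm1}$ within distance $4\ell_r$ of $J^{r-1}$. Hence $e^{(r)}$ is supported in $(J^r\setminus J^{r-1})\times\Delta$.

In the rescaled coordinates, $g$ is translation by $1/\ell_r$ and $\hat G_r^{\pm1}$ are moderate. So each $C^k$ norm of $e^{(r)}-\mathrm{id}$ is at most a moderate multiple of $1/q_n$. By Lemma 4(ii), this remains true after transport to $\mathbb T^d$ by $\Gamma_n$.

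Let $\psi_n$ be $\hat G_1\cdots\hat G_R$, transported to $\mathbb T^d$. The support of $e^{(r)}$ is disjoint from those of $\hat G_1,\dots,\hat G_{r-1}$, so it commutes with them. By induction,
$$\psi_ng\psi_n^{-1}=e^{(R)}\cdots e^{(1)}g.\tag{3}$$
The maps $e^{(r)}$ have disjoint supports, which proves (b).

The gates change $s$ by at most $\sum\ell_r=o(N_n)$ in total. So in the range considered in (a), $\psi_n$ acts as $\tilde G_1\cdots\tilde G_R$. All the maps $G_r$ and $\tilde G_r$ preserve measure and commute with $s\mapsto s+1$. Therefore $\tilde G_1\cdots\tilde G_R$ differs from $\Psi_n$ on measure $O(\sum\delta_r)=O(n^{-2})$ per period. This proves (a). ∎

### 3.3 The limit map

Given rearrangements $\Psi_n$ for $n\ge n_0$, put
$$\Phi_n=\psi_{n_0}\cdots\psi_{n-1},\qquad f_n=\Phi_ng\Phi_n^{-1}.$$
The ramps of each box miss all earlier boxes. As in (3), this gives $f_n=e_{n-1}\cdots e_{n_0}g$, where the $e_j$ have disjoint supports.

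Thus $f_n$ and $f_n^{-1}$ converge in $C^\infty$. The limit $f$ is a volume-preserving diffeomorphism, and
$$f=f_n\quad\text{outside a set of measure }O(4^{-n}).\tag{4}$$
Taking $n_0$ large gives the last assertion of Theorem 1. It remains to choose the $\Psi_n$ so that $f$ is isomorphic to $T$.

## 4. Towers of low entropy in $X$

We now build towers in $X$ with about the same heights as the boxes. Their itineraries must be describable by a moderate number of digits.

### 4.1 Markers and clocks

**Lemma 7.** *There is a function $\eta$, with $\eta(\ell)=O(\ell^\varepsilon)$ for all $\varepsilon>0$, that has the following property. For every $Q$ there is a set $A$ of positive measure, with return times greater than $Q$, such that $H_\ell(1_A)\le\eta(\ell)$ for all $\ell$.*

*Proof.* Suppose first that every slow partition has almost surely periodic names. By ergodicity, each generates a finite cyclic factor. Joins of slow partitions are slow and $X$ is nonatomic, so the periods are unbounded. Let $A$ be an atom of a cyclic factor of period greater than $Q$. Its indicator has at most $\ell+1$ names of length $\ell$.

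Otherwise, fix a slow $P$ whose names are not almost surely periodic. We claim that a sequence $(c_j)$ is periodic if each of its windows of length $3Q$ has a period at most $Q$. Indeed, if the windows $[0,3Q)$ and $[1,3Q]$ have periods $p,p'\le Q$, then
$$c_{3Q}=c_{3Q-p'}=c_{3Q-p'-p}=c_{3Q-p}.$$
So the period $p$ propagates to the right, and likewise to the left.

Hence some $P$-word of length $3Q$ has positive probability and no period at most $Q$. Let $A$ be its cylinder. Its return times exceed $Q$. For $\ell\le Q$, the function $1_A$ has at most $\ell+1$ names of length $\ell$. For $\ell>Q$, such a name is determined by a $P$-name of length $4\ell$. Take $\eta(\ell)=\log(\ell+1)+H_{4\ell}(P)$. ∎

Call $\beta\in\mathbb T^2$ *generic* if $e^{2\pi ik\cdot\beta}$ is not an eigenvalue of $T$ for any $k\in\mathbb Z^2\setminus\{0\}$. Almost every $\beta$ is generic. With $A$ as in Lemma 7, define the *clock* $\gamma(\xi)=j\beta$, where $j\ge0$ is least with $T^{-j}\xi\in A$.

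**Lemma 8.** *Let $\beta$ be generic and let $W$ be a finite-valued function on $X$. As $Q\to\infty$, the law of $(W,\gamma)$ converges weakly to $\mathrm{law}(W)\otimes\mathrm{Leb}$.*

*Proof.* We have $\gamma\circ T=\gamma+\beta$ outside a set of measure at most $1/Q$. So any weak $L^2$ limit $\varphi$ of $e^{2\pi ik\cdot\gamma}$ satisfies $\varphi\circ T=e^{2\pi ik\cdot\beta}\varphi$. For $k\ne0$ this forces $\varphi=0$. ∎

### 4.2 Parameters

Choose an increasing generating sequence of slow partitions $P_n$. By repeating its terms often enough, we may assume that
$$m_n=H_\ell(P_{n+1})+n\big(\eta(\ell)+2\log(2\ell)\big),\qquad\text{where }\ell=3q_{n+1}^2,$$
is moderate. Starting from $k_1=1$, define
$$\mathcal E_n=m_n+\sum_{j\le n}(dk_j+j),\qquad k_n'=\lceil n^2\mathcal E_n\rceil+n,$$
$$L_n=k_n'+n^3,\qquad k_{n+1}=L_n+n^3+1.$$
The sums $\Sigma_n=\sum_{j\le n}k_j$ satisfy $\Sigma_{n+1}\le Cn^2(\Sigma_n+m_n+n^2)$. Since $(Cn^2)^n$ is moderate, all these sequences are moderate. We use this sequence $L_n$ in Section 3. It does not depend on $n_0$, and $L_n\ge k_n$.

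### 4.3 The towers

For $n\ge n_0$ we construct decreasing sets $B_n\subset X$ and labels $\lambda_n:B_n\to\mathcal D_{k_n}$. We put $\lambda_n=*$ off $B_n$.

Let $\mu_n=\mu(\cdot\mid B_n)$, and let $R_i^n$ be the $i$th return time to $B_n$, with $R_0^n=0$. For $\xi\in X$, let $\xi^{(n)}=T^{-j_n(\xi)}\xi$ be its last visit to $B_n$, where $j_n(\xi)\ge0$. Call a point of $B_n$ *regular* if
$$|R_i^n-i\bar h_n|\le3q_{n-1}\qquad(0\le i\le a_n).$$

We require four properties.

* **(T1)** $R_1^n\le2q_n$.
* **(T2)** The regular points have $\mu_n$-measure at least $1-n^{-2}$.
* **(T3)** Under $\mu_n$, the law of $\lambda_n$ is within $5n^{-2}$ of uniform.
* **(T4)** $\lambda_n$ is a function of $(P_n,Z_{n_0},\dots,Z_n)\circ T^j$, $|j|\le q_n^2$. Here the $Z_i$ are auxiliary partitions satisfying $H_\ell(Z_i)\le\eta(\ell)+2\log(2\ell)+dk_i+i$ for all $\ell$.

By (T1), (T2) and Kac's formula, $1/\mu(B_n)=h_n(1+O(n^{-2}))$. Also, regular points have $R_1^n>h_n$. Consequently,
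$$\mathrm{law}_\mu(\xi^{(n)},j_n(\xi))\ \text{ is within }O(n^{-2})\text{ of }\ \mu_n\otimes\mathrm{Unif}\{0,\dots,h_n-1\}.\tag{5}$$

Suppose that level $n$ has been constructed.

**Coding the itineraries.** Put
$$W(\xi)=\big((\lambda_n,P_{n+1})(T^j\xi^{(n)})\big)_{0\le j\le2q_{n+1}}.$$
By (T1) and (T4), the entropy of $W$ is at most $\mathcal E_n$. By Markov's inequality, the values of probability at least $2^{-n^2\mathcal E_n}$ have total mass at least $1-n^{-2}$. There are at most $2^{n^2\mathcal E_n}$ such values. Rounding their probabilities gives a function $\tilde W$ on $Y$, constant on the cubes of $\mathcal D_{k_n'}$, whose law is within $2n^{-2}$ of that of $W$.

Put $k=dk_{n+1}+n+1$. For each value $\mathbf w$ of $\tilde W$, choose a map
$$\Lambda(\mathbf w,\cdot):\{0,1\}^k\to\{D\in\mathcal D_{k_{n+1}}:\tilde W(D)=\mathbf w\}$$
whose fibres have sizes as equal as possible. For the other values of $W$, define $\Lambda$ arbitrarily. If $\mathbf t$ is uniform in $\{0,1\}^k$ and independent of $W$, then
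$$\Lambda(W,\mathbf t)\text{ is within }3n^{-2}\text{ of uniform},\qquad \Pr\big[\tilde W(\Lambda(W,\mathbf t))\ne W\big]\le2n^{-2}.\tag{6}$$

**The next tower.** Choose a generic $\beta=(\beta_1,\beta_2)$ with $|1/\beta_1-\bar h_{n+1}|\le1/a_{n+1}$. Let $\gamma=(\gamma_1,\gamma_2)$ be its clock, for a large $Q$. Call $\xi$ a *tick* if $\gamma_1(\xi)\in[0,\beta_1)$. Let $\mathbf t(\xi)$ be the first $k$ binary digits of $\gamma_2(\xi)$. Define
$$B_{n+1}=\{\xi^{(n)}:\xi\text{ a tick}\},\qquad \lambda_{n+1}(\xi^{(n)})=\Lambda(W(\xi),\mathbf t(\xi)).$$
If several ticks give the same point, use the earliest. Note that $W(\xi)=W(\xi^{(n)})$.

Let $Z_{n+1}$ record $\mathbf t$ and whether the point is a tick. Its name of length $\ell$ is determined by the name of $1_A$ and the position of $\gamma$ in a partition into at most $2\ell\cdot2^k\ell$ rectangles. This gives the entropy bound in (T4). The dependence asserted in (T4) follows from the definitions.

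Every point of $A$ is a tick, so consecutive ticks are at most $\lceil1/\beta_1\rceil$ apart. Hence $R_1^{n+1}\le\lceil1/\beta_1\rceil+2q_n\le2q_{n+1}$, which is (T1).

Call a tick *clean* if its orbit avoids $A$ for $3q_{n+2}$ steps in both directions. As $Q\to\infty$, the measure of the ticks tends to $\beta_1$, and the measure of the unclean ticks tends to zero. Around a clean tick, the $i$th tick occurs within 1 of time $i/\beta_1$, for $|i|\le a_{n+1}+1$. These ticks are more than $2q_n$ apart.

So $\xi\mapsto\xi^{(n)}$ is injective on clean ticks. It preserves their measure, being piecewise a power of $T$. Their images are regular points of $B_{n+1}$, because the error in their return times is at most $2q_n+2$. For large $Q$ this proves (T2). Together with Lemma 8 and (6), it also proves (T3) and
$$\tilde W(\lambda_{n+1}(\xi))=W(\xi)\quad\text{for most }\xi\text{ under }\mu_{n+1}.\tag{7}$$

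To start the induction, use the same construction with $B_{n_0-1}=X$ and $W$ constant.

**Reading an itinerary.** A value $\mathbf w=W(\xi)$ determines, for $0\le i\le a_n$, the return time $R_i(\mathbf w)=R_i^n(\xi^{(n)})$. It also determines the label $D_i(\mathbf w)\in\mathcal D_{k_n}$ seen at that return, and whether $\xi^{(n)}$ is regular. In that case we call $\mathbf w$ regular.

The first return map preserves $\mu_n$. So (5), (T2) and (T3) show that, for $y$ uniform in $Y$,
$$\tilde W(y)\text{ is regular for most }y,\qquad D_i(\tilde W(y))\text{ is nearly uniform},\tag{8}$$
with constants independent of $i$.

## 5. Matching the boxes with the towers

### 5.1 Choice of the rearrangements

For $y=(s,x,z)\in Y$ and $0\le i\le a_n-5$, write
$$(s-t_i(x),\alpha_i(x),z)=\iota_i(y)-r_i(y),\qquad \iota_i(y)\in Y,\quad r_i(y)\in\mathbb Z.$$
By Lemma 4(iii),
$$\Gamma_{n+1}(y+j)=\Gamma_n\big(\iota_i(y)+j-r_i(y)\big),\qquad r_i(y)=i\bar h_n+O(q_{n-1}).\tag{9}$$
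The map $(i,y)\mapsto\iota_i(y)$ is injective. It sends the uniform law on pairs to the uniform law on a subset of $Y$ of measure $1-O(8^{-n})$.

**Lemma 9.** *Fix $l\ge0$. Outside a set of pairs $(i,y)$ of probability $O(2^{-n})$, uniformly in $l$:*

*(a) $i$ and $[y]_{l+n^3}$ determine $[\iota_iy]_l$;*

*(b) $[\iota_iy]_{l+n^3}$ determines $i$, $[y]_l$ and $r_i(y)$.*

*Proof.* Discard the pairs for which $y$ or $\iota_iy$ is within $2^{-l-n}$ of the boundary of its cube in $\mathcal D_l$. For a remaining pair, consider
$$(s',x',z')\mapsto\big(s'-t_i(x')+r_i(y),\ \alpha_i(x'),\ z'\big).$$
This map sends $y$ to $\iota_iy$ and is bi-Lipschitz with constant $2^{O(n^2)}$. So it maps $[y]_{l+n^3}$ into $[\iota_iy]_l$, and the image of $[y]_l$ contains $[\iota_iy]_{l+n^3}$. The first fact gives (a). The second, together with injectivity, gives (b). ∎

Apply Lemma 9(b) with $l=k_n'$. It gives functions $F:Y\to\mathcal D_{k_n}$ and $\vartheta:Y\to\mathbb Z$, constant on the cubes of $\mathcal D_{L_n}$, such that for most $(i,y)$
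$$F(\iota_iy)=D_i(\tilde W(y)),\qquad \vartheta(\iota_iy)=r_i(y)-R_i(\tilde W(y)).\tag{10}$$
The last difference is $O(q_{n-1})$ when $\tilde W(y)$ is regular. So we may take $|\vartheta|\le nq_{n-1}$ everywhere.

By (8), the law of $F$ is nearly uniform. For each $D\in\mathcal D_{k_n}$, match as many $\mathcal D_{L_n}$-cubes of $F^{-1}(D)$ as possible with subcubes of $D$. Extend this matching to a permutation $\pi$. Then
$$[\pi y]_{k_n}=F(y)\quad\text{for most }y.\tag{11}$$
The pair $(\pi,\vartheta)$ defines $\Psi_n$. Section 3 now provides $\psi_n$, $\Phi_n$ and $f$.

### 5.2 Finite codings

For $l\ge0$, define a finite partition $C_n^l$ of $\mathbb T^d$ by
$$C_n^l(\Gamma_n(y+j))=([y]_{k_n+l},j)\qquad(y\in Y,\ 0\le j<h_n),$$
with value $*$ elsewhere. On the torus put $c_n'=C_n^0\circ\Phi_n^{-1}$. On $X$ put
$$c_n(\xi)=(\lambda_n(\xi^{(n)}),j_n(\xi))\quad\text{if }j_n(\xi)<h_n,$$
with value $*$ otherwise. The functions $c_n$ and $c_n'$ take values in the same finite set $\mathcal A_n$.

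**Lemma 10.** *There are maps $S_n:\mathcal A_n\to\mathcal A_n$ and $p_n:\mathcal A_{n+1}\to\mathcal A_n$ with the following properties.*

*(i) The laws of $c_n$ and $c_n'$ differ by $O(n^{-2})$.*

*(ii) At most points, $c_nT=S_nc_n$ and $c_n'f=S_nc_n'$.*

*(iii) At most points, $c_n=p_nc_{n+1}$ and $c_n'=p_nc_{n+1}'$.*

*(iv) Every measurable subset of $X$ is a limit in measure of $c_n$-measurable sets. The same holds for $\mathbb T^d$ and $c_n'$.*

*Proof.* (i) Both laws are nearly uniform on $\mathcal D_{k_n}\times\{0,\dots,h_n-1\}$, by (5), (T3) and Lemma 4(i).

(ii) Let $S_n(D,j)=(D,j+1)$ for $j<h_n-1$, and let $S_n=*$ otherwise. The first identity holds unless $j_n(\xi)\ge h_n-1$ or $T\xi\in B_n$. The second follows from (4) and $\Phi_n^{-1}f_n=g\Phi_n^{-1}$.

(iii) For $0\le j<h_{n+1}$, put $i=\lfloor j/\bar h_n\rfloor$. Call $j$ *central* if
$$2N_n\le j-i\bar h_n\le h_n-2N_n.$$
We have $h_{n+1}/\bar h_n=a_n\big(1-(n+1)^{-2}+O(2^{-n})\big)$. Therefore $i\le a_n-5$. Moreover, for uniform $j$, the index $i$ is nearly uniform and most $j$ are central.

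When $j$ is central and $\mathbf w=\tilde W(D)$ is regular, define
$$p_n(D,j)=\big(D_i(\mathbf w),\ j-R_i(\mathbf w)\big).$$
In this case $0\le j-R_i(\mathbf w)<h_n$ and $j<R_{i+1}(\mathbf w)$. In all other cases put $p_n=*$.

Consider $X$ first. By (5), (7), (8) and (T3), most $\xi$ have $c_{n+1}(\xi)=(D,j)$ with $j$ central and with $\tilde W(D)=W(\xi^{(n+1)})$ regular. For such $\xi$, the point $\xi^{(n)}$ is the $i$th return of $\xi^{(n+1)}$ to $B_n$. Hence $c_n(\xi)=p_n(D,j)$.

On the torus, central $j$ satisfy $j-r_i(y)\in[N_n,h_n-N_n]$. By (9), Proposition 5(a) and (10), for most $(y,j)$ we have
$$\psi_n\Gamma_{n+1}(y+j)=\Gamma_n\big(\pi\iota_iy+j-R_i(\tilde W(y))\big).\tag{12}$$
By (10) and (11), it follows that $C_n^0\psi_n=p_nC_{n+1}^0$ at most points. Since $\Phi_n^{-1}=\psi_n\Phi_{n+1}^{-1}$, this proves (iii).

(iv) By (5) and (7), $P_{n+1}$ agrees with a function of $c_{n+1}$ at most points. The $P_n$ increase and generate, which proves the claim for $X$.

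For the torus, the cube $[\pi\iota_iy]_{k_n+l+1}$ is determined by $[\iota_iy]_{L_n+l+1}$. By Lemma 9(a), for most pairs the latter is determined by $i$ and $[y]_{k_{n+1}+l}$. So (12) shows that $C_n^{l+1}\psi_n$ agrees with a function of $C_{n+1}^l$ at most points, uniformly in $l$.

Iterate this for $n>n_1$. We find that $C_{n_1}^{\,n-n_1}\circ\Phi_{n_1}^{-1}$ agrees with a function of $c_n'$ outside a set of measure $O(1/n_1)$. For fixed $n_1$, these partitions increase with $n$ and separate the points of a set of measure $1-O(n_1^{-2})$. Hence any measurable set is within $O(1/n_1)$ of a $c_n'$-measurable set for all large $n$. Let $n_1\to\infty$. ∎

### 5.3 End of the proof of Theorem 1

The errors in Lemma 10 are summable. By (iii) and the Borel–Cantelli lemma, the limits
$$\bar c_n=\lim_{k\to\infty}p_n\cdots p_{k-1}c_k,\qquad \bar c_n'=\lim_{k\to\infty}p_n\cdots p_{k-1}c_k'$$
exist almost everywhere. At almost every point they agree with $c_n$ and $c_n'$, respectively, for all large $n$.

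The maps $\bar c=(\bar c_n)$ and $\bar c'=(\bar c_n')$ take values in the inverse limit of $(\mathcal A_n,p_n)$. By (i), they have the same law. By (iv), each generates the full $\sigma$-algebra, so each is an isomorphism of standard probability spaces. Thus $\Xi=(\bar c')^{-1}\circ\bar c$ is an isomorphism from $(X,\mu)$ to $(\mathbb T^d,\mathrm{Leb})$.

Finally, by (ii) and Borel–Cantelli, for almost every $\xi$ and all large $n$,
$$\bar c_n'(\Xi T\xi)=\bar c_n(T\xi)=S_n\bar c_n(\xi)=S_n\bar c_n'(\Xi\xi)=\bar c_n'(f\Xi\xi).$$
A point of the inverse limit is determined by its coordinates of large index. Hence $\Xi T=f\Xi$ almost everywhere. ∎

## References

[A] A. Avila, *Distortion elements in $\mathrm{Diff}^\infty(\mathbb R/\mathbb Z)$*, arXiv preprint, 2008.

[AK] D. V. Anosov and A. B. Katok, *New examples in smooth ergodic theory. Ergodic diffeomorphisms*, Trans. Moscow Math. Soc. 23 (1970), 1–35.

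[AOW] P. Arnoux, D. S. Ornstein and B. Weiss, *Cutting and stacking, interval exchanges and geometric models*, Israel J. Math. 50 (1985).

[B] M. Benhenda, *Non-standard smooth realization of shifts on the torus*, J. Mod. Dyn. 7 (2013).

[Be] V. E. Beneš, *Mathematical Theory of Connecting Networks and Telephone Traffic*, Academic Press, 1965.

[BH] M. Briane and L. Hervé, *Asymptotics of ODE's flows everywhere or almost-everywhere in the torus: from rotation sets to homogenization of transport equations*, arXiv preprint, 2021.

[CF] D. Calegari and M. Freedman, *Distortion in transformation groups*, Geom. Topol. 10 (2006).

[FK] B. Fayad and A. Katok, *Constructions in elliptic dynamics*, Ergodic Theory Dynam. Systems 24 (2004), 1477–1520.

[FSW] B. Fayad, M. Saprykina and A. Windsor, *Non-standard smooth realizations of Liouville rotations*, Ergodic Theory Dynam. Systems 27 (2007), 1803–1818.

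[FW1] M. Foreman and B. Weiss, *From odometers to circular systems: a global structure theorem*, arXiv:1703.07093.

[FW2] M. Foreman and B. Weiss, *A symbolic representation for Anosov–Katok systems*, J. Anal. Math. 137 (2019).

[LT] D. Lind and J.-P. Thouvenot, *Measure-preserving homeomorphisms of the torus represent all finite entropy ergodic transformations*, Math. Systems Theory 11 (1977).

[M] C. Moore, *Unpredictability and undecidability in dynamical systems*, Phys. Rev. Lett. 64 (1990).

[O] OpenAI, *A zero-entropy system without a smooth positive-volume model*, preprint, September 2026, github.com/openai/math.
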